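\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newenvironment{proof}[1][Proof]{\noindent{\sc #1:}}{$\Box$ \vspace{2ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tr}{\mathrm{tr}}
\begin{document}

\begin{center}
{\Large Cutoff at the Entropy Bound for Neat Riffle Shuffles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In the Markov model of riffle shuffling, successive cards fall from opposite hands with probability $p$. For every fixed $p$ in an interval $(p_0,1)$, this shuffle of $n$ cards is shown to have a total variation cutoff at $\log_2 n/h(p)$ steps, where $h$ is the binary entropy function. Thus a neat dealer mixes the deck as soon as the shuffles have used enough randomness. For all $p$, the entropy of the deck is shown to grow at the largest possible rate until it saturates.
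\end{abstract}

\section{Introduction and Background}

A riffle shuffle consists of a cut and an interleaving. For the Gilbert-Shannon-Reeds (GSR) model, Bayer and Diaconis \cite{BD} proved that the distance to uniform falls abruptly from 1 to 0 after $\frac32\log_2n$ shuffles. One would like to know what replaces this theorem when people shuffle differently.

Uneven cuts are now well understood. For the biased shuffles of Diaconis, Fill, and Pitman \cite{DFP}, Fulman \cite{Fu} gave an upper bound of the same order as the lower bounds of Lalley \cite{La2}. Sellke \cite{Se} located the cutoff, and Sellke, Shi, and Wang \cite{SSW} extended this to general cuts. In all of this work the interleaving is uniform given the cut. Removing that assumption is singled out in \cite{SSW} as the main remaining challenge.

The standard model of non-uniform interleaving is the Markov model (see Diaconis \cite{Di}). Fix $0<p<1$. A {\it Markov word} is a random $w\in\{0,1\}^n$ whose first letter is fair, and in which each later letter differs from the one before it with probability $p$, independently.

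\begin{center}
Descriptions of the Markov Shuffle
\end{center}

\begin{enumerate}
\item Choose a Markov word $w$. Cut off as many cards as $w$ has zeros, and call this packet 0 and the rest packet 1. The $i$th card of the new deck is the next card of packet $w_i$.
\item For the inverse shuffle, give the card in position $i$ the label $w_i$. Then move the cards labeled 0 above those labeled 1, preserving the order within each group.
\end{enumerate}

The case $p=\frac12$ is the GSR shuffle. The shuffle is called clumpy for $p<\frac12$, and a dealer shuffle for $p>\frac12$. Values of $p$ near 1 describe a neat dealer, whose hands nearly alternate. Jonasson and Morris \cite{JM} proved that $O(\log^4n)$ shuffles suffice for each $p$.

Let $P$ be the law of the inverse shuffle and $U$ the uniform law on $S_n$. Inversion does not change the distance to $U$, so we work with $P$. Logarithms are to base 2, and
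\[ L=\log n,\qquad h=-p\log p-(1-p)\log(1-p). \]
A shuffle uses about $hn$ random bits and a uniform deck has about $nL$, so $L/h$ shuffles are necessary. (Entropy lower bounds for riffle shuffles are studied by Lalley \cite{La1}.) Our main result is that for a neat dealer they are also sufficient.

\begin{theorem}\label{main}
There is a $p_0<1$ such that for every fixed $p\in(p_0,1)$ and $\epsilon\in(0,1)$, as $n\to\infty$,
\[ \|P^{*\lfloor(1-\epsilon)L/h\rfloor}-U\|_{TV}\to1,\qquad \|P^{*\lceil(1+\epsilon)L/h\rceil}-U\|_{TV}\to0. \]
\end{theorem}

The corresponding statement for Shannon entropy $H$ needs no restriction on $p$.

\begin{theorem}\label{ent}
For every $p\in(0,1)$ and $k=O(L)$, $\ H(P^{*k})=n\min(kh,L)+o(nL)$.
\end{theorem}

Section \ref{sent} proves Theorem \ref{ent}. Sections \ref{ssets} and \ref{srep} show that $CL/p$ shuffles, with $C$ absolute, dispose of the representations of $S_n$ of small dimension. Using these results one after the other overshoots $L/h$ by a multiple of $L$. Section \ref{stime} makes the same shuffles serve both purposes. It blurs the initial and final positions in turn, and halves the number of blurred binary digits at each turn.

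We use the following conventions. Constants may depend on $p$ and on other fixed parameters unless they are called absolute, $n$ is large, and harmless rounding is omitted. Permutations are multiplied from left to right, so $f*g$ means $f$ and then $g$. A signed measure $f$ on $S_n$ has density $n!f$ and Fourier transform $\hat f(\lambda)=\sum_xf(x)\rho_\lambda(x)$. Here $\rho_\lambda$ is the unitary irreducible representation of shape $\lambda$, with dimension $d_\lambda$ and character $\chi_\lambda$. Unmarked matrix norms are operator norms. By Plancherel's formula,
\begin{equation}\label{planch}
\|f\|_1^2\le n!\sum_xf(x)^2=\sum_\lambda d_\lambda\|\hat f(\lambda)\|_{HS}^2 .
\end{equation}
Beyond textbook material, four results are quoted.

\begin{enumerate}
\item[(A)] (Liebeck and Shalev \cite[Theorem 2.6]{LiS}) $\sum_\lambda d_\lambda^{-2}=2+o(1)$.
\item[(B)] (Larsen and Shalev \cite{LaS}) For each $\epsilon>0$ there is an $\ell$ such that, for large $n$, $|\chi_\lambda(x)|\le d_\lambda^\epsilon$ for all $\lambda$ and all $x\in S_n$ with no cycle shorter than $\ell$.
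\item[(C)] (Tropp \cite{Tr}) Let $Z_i$ be $n\times n$ martingale differences such that always $\|Z_i\|\le R$ and $\|\sum Z_iZ_i^T\|,\|\sum Z_i^TZ_i\|\le V$. Then $\Pr(\|\sum Z_i\|\ge t)\le2n\exp(-t^2/(2V+Rt))$.
\item[(D)] (Mackey et al.\ \cite[Corollary 10.3]{Ma}, after Hermitian dilation) Let $A_{ij}$, $1\le i,j\le u$, be $u\times u$ matrices with sum zero, $\|A_{ij}\|\le R$, and $\|\sum A_{ij}A_{ij}^T\|,\|\sum A_{ij}^TA_{ij}\|\le uV$. For uniform $\pi\in S_u$, $\Pr(\|\sum_iA_{i\pi(i)}\|\ge t)\le2u\exp(-t^2/(12V+6Rt))$.
\end{enumerate}

\section{The Entropy of a Shuffled Deck}\label{sent}

This section shows that shuffling wastes almost no entropy. The idea is that the next label of a card looks fair unless one of its neighbors can be guessed, and that a card whose neighbors can often be guessed has a known position.

The first lemma treats one shuffle. Its proof reveals extra samples until a conditional probability stabilizes, as in the pinning lemma of Montanari \cite{Mo}.

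\begin{lemma}\label{one}
For each $\delta>0$ there are $K$ and $J$ with the following property. Let $X$ be a random assignment of positions to cards, $W$ a discrete random variable, and $w$ a Markov word independent of $(X,W)$. Put $\sigma_a=w_{X(a)}$. Then, on an enlarged probability space, there are a random set $S$ of cards and a random map $b$ from $S$ to the cards such that $0<|X(b(a))-X(a)|\le K$ for $a\in S$, and
\[ H(S,b\mid W)\le Jn,\qquad H(\sigma\mid W)\ge n-(1-h)\E|S|-5\delta n. \]
\end{lemma}

\begin{proof}
Write letters as $\pm1$. Choose $K$ so that a letter has conditional mean at most $\delta$ in absolute value, given all letters more than $K$ places away. Give the cards independent uniform ranks $r_a\in[0,1]$. Let $T_a$ be the set of cards of smaller rank than $a$, let $N_a$ be the set of other cards within distance $K$ of $a$, and let $A_a$ be the event $N_a\cap T_a=\emptyset$.

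Let $\sigma^1,\sigma^2,\ldots$ be made from the same $X$ with independent words. Put $\F_j=(W,\sigma^1,\ldots,\sigma^j)$ and $q_{a,j}=\Pr(A_a\mid r,\F_j)$. Set $q=\delta^{2K+1}/2$. Each $q_{a,j}$ is a bounded martingale in $j$, so some $j\le(\delta q)^{-2}$ satisfies $\sum_a\E|q_{a,j+1}-q_{a,j}|\le\delta qn$. Fix this $j$, take $\sigma=\sigma^{j+1}$, and put
\[ m_a=\E(\sigma_a\mid\sigma_{T_a},r,\F_j),\qquad \xi_a=1(q_{a,j}\ge q)/q_{a,j}. \]
Then
\[ \E[1(q_{a,j}\ge q)m_a^2]=\E[\xi_aq_{a,j}\sigma_am_a]\le\E[\xi_a1_{A_a}\sigma_am_a]+q^{-1}\E|q_{a,j+1}-q_{a,j}|, \]
since $\xi_a\sigma_am_a$ is a function of $(r,\F_{j+1})$. Conditioning on $(X,r,\F_j,\sigma_{T_a})$ bounds the first term on the right by $\delta\E[\xi_a1_{A_a}]\le\delta$. Hence
\begin{equation}\label{msq}
\sum_a\E[1(q_{a,j}\ge q)m_a^2]\le2\delta n.
\end{equation}

Let $\tau=\delta q^2/(2K)$ and $\Lambda_a=\{b:\Pr(b\in N_a\mid\F_j)\ge\tau\}$, a set of at most $2K/\tau$ cards. Let $S$ be the set of $a$ for which $N_a$ meets $\Lambda_a$, and let $b(a)$ be the least common element. Since $j$ is bounded, $H(S,b\mid W)\le Jn$ for a constant $J$.

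Call $a$ free if $\Pr(a\notin S\mid\F_j)\ge\delta$. The expected number of cards that are not free is at most $\E|S|+\delta n$. Fix $\F_j$, a free card $a$, and $r_a\le1-\delta$. As a function of the other ranks, $\Pr(a\notin S,A_a\mid r,\F_j)$ has mean at least $2q$. Its variance is at most the chance that two independent samples of $N_a$ given $\F_j$ avoid $\Lambda_a$ and meet each other, which is at most $2K\tau$. By Chebyshev's inequality, a free card therefore has $\Pr(q_{a,j}<q\mid\F_j)\le2\delta$. With (\ref{msq}) this gives $\E\sum_{a\ {\rm free}}m_a^2\le4\delta n$.

By the chain rule, $H(\sigma\mid W)\ge\sum_aH(\sigma_a\mid\sigma_{T_a},r,\F_j)$. For each value of $\F_j$, the term of $a$ is at least $\E(1-m_a^2\mid\F_j)$. It is also at least $h$. To see this, condition on $X$ as well. What remains is the entropy of a letter given the letters of smaller rank. This decreases to a limit as the word is lengthened on both sides, and the limit is $h$ because the sum over all letters is $H(w)$ (cf.\ Kieffer \cite{Ki}). Use the first bound for free cards and the second for the others.
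\end{proof}

To obtain large deviation bounds we allow the words to be slightly dependent. A {\it perturbed run} consists of a random initial permutation $X_0$ and words $w^1,\ldots,w^k$, with $k=O(L)$ and $\sum_t\kappa_t=o(nL)$. Here $\kappa_t$ is the expected relative entropy of the law of $w^t$ given the past with respect to the Markov law. Conditioning independent Markov words on an event of probability $n^{-o(n)}$ gives a perturbed run.

Let $X_t(a)$ be the position of card $a$ at time $t$. Let the {\it column} $\sigma^t$ list the labels that the cards receive in shuffle $t$. Three facts will be used repeatedly.

\begin{enumerate}
\item[(i)] $H(X_t)\ge H(X_{t-1}\mid w^t)\ge H(X_{t-1})-\kappa_t$. The same holds if a step applies the inverse permutation.
\item[(ii)] The deck at time $t$ is sorted by $\sigma^t$, then by $\sigma^{t-1}$, and so on. So for $u\le L+1$, the last $u$ labels of a card can be read from its position, given the number of cards with each string of $u$ labels. These counts take $2^{O(n)}$ values.
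\item[(iii)] For all but $o(L)$ times $t$, the word $w^t$ can be coupled with a Markov word independent of the past so that the expected number of differing letters is $o(n)$, uniformly in $t$. Call these times {\it ordinary}.
\end{enumerate}

For (iii), use the letter by letter coupling of Marton \cite{Mar}. The chance $e_i$ of a difference at letter $i$ satisfies $e_i\le|1-2p|e_{i-1}+\Delta_i$, where $\sum_i\Delta_i=O(\sqrt{n\kappa_t})$ by Pinsker's inequality.

\begin{lemma}\label{many}
For each $\delta>0$ there is an $R$ with the following property. In a perturbed run let $t+1,\ldots,t+R$ be ordinary, and let $W$ be determined by the run up to time $t$. Let $v\ge\delta L$ and $Y_a=f(X_t(a))$, where $f$ is a random map into $\{0,1\}^v$ with $H(f)=O(n)$. Then
\[ \frac1RH(\sigma^{t+1},\ldots,\sigma^{t+R}\mid W)\ge hn+(1-h)\frac{H(Y\mid W)}v-10\delta n. \]
\end{lemma}

\begin{proof}
For $0\le i<R$ apply Lemma \ref{one} to $X_{t+i}$ and $(W,\sigma^{t+1},\ldots,\sigma^{t+i})$, obtaining $(S_i,b_i)$. Changing $o(n)$ labels changes an entropy by $o(n)$. By (iii) it therefore suffices to show that
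\begin{equation}\label{avg}
\frac1R\sum_i\E|S_i|\le n-H(Y\mid W)/v+4\delta n.
\end{equation}

Join $a$ to $b_i(a)$ for all $i$ and all $a\in S_i$. Call a component of this graph small if it has at most $\delta^{-2}$ cards, and let $N$ be the number of cards in small components. Reveal $f$, the $R$ words, the $R$ columns, the pairs $(S_i,b_i)$, and the offsets $X_{t+i}(b_i(a))-X_{t+i}(a)$. Given $W$, this costs $O(n)$ bits. Now the position at time $t$ of one card determines that of every card in its component. Hence
\[ H(Y\mid W)\le O(n)+\delta^2nL+v\E N,\qquad\mbox{so}\qquad\E N\ge H(Y\mid W)/v-2\delta n. \]

Call $(a,i)$ slow if some card is within distance $K$ of $a$ at time $t+i$ and again at a time in $[t+i+R_0,t+R]$. Two cards within distance $K$ remain so while their labels agree. A Markov word gives them different labels with probability at least $c=\min(p,1-p)$. With probability $1-o(1)$, all $R$ shuffles have the form $x\mapsto(x+nw_x)/2+o(n)$. Then nearby cards with different labels stay at cyclic distance at least $2^{-R}n-o(n)$ until time $t+R$. So for each $i$ the expected number of slow $(a,i)$ is at most $2Kn(1-c)^{R_0}+o(n)$, which is at most $\delta n$ for a suitable $R_0$.

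A card $a$ in a small component has at most $\delta^{-2}R_0$ indices $i$ for which $a\in S_i$ and $(a,i)$ is not slow. Thus $\sum_i\E|S_i|\le R(n-\E N)+\delta Rn+\delta^{-2}R_0n$. Taking $R\ge\delta^{-3}R_0$ gives (\ref{avg}).
\end{proof}

\begin{prop}\label{transport}
Let $0\le s\le u\le L$. If the first $s$ columns of a perturbed run have entropy $ns-o(nL)$, then at time $s+(u-s)/h$ the last $u$ columns have entropy $nu-o(nL)$.
\end{prop}

\begin{proof}
A column has at most $n$ bits. Passing to a subsequence, we may assume that $s/L\to s_0$ and that $H(\sigma^i:xL<i\le yL)/(nL)$ converges uniformly to a Lipschitz function $\gamma(x,y)$. Let $0<v<x$ and $y-x+v<1$. By (ii), Lemma \ref{many} applies at time $yL$ with $W$ the columns in $(xL,yL]$ and $Y$ the preceding $vL$ columns. Summing over consecutive groups of $R$ shuffles, and letting $n\to\infty$ and then $\delta\to0$, gives
\[ \partial_y\gamma(x,y)\ge h+(1-h)\frac{\gamma(x-v,y)-\gamma(x,y)}v \]
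almost everywhere. Let $v\to0$ through the rationals. Then $\partial_y\gamma+(1-h)\partial_x\gamma\ge h$ almost everywhere in the region $x>0$, $0<y-x<1$. By Fubini's theorem and continuity, $\gamma$ increases at rate at least $h$ along every segment of direction $(1-h,1)$ in the closure of this region. Starting from $\gamma(0,s_0)=s_0$ gives $\gamma((1-h)\tau,s_0+\tau)\ge s_0+h\tau$ whenever $s_0+h\tau\le1$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ent}]
The upper bound holds since a word has entropy $1+(n-1)h$ and $\log n!\le nL$. For the lower bound take $s=0$ and $u=\min(kh,L)$ in Proposition \ref{transport}, and use (ii) and (i).
\end{proof}

Two further consequences are needed. From now on $s$ is a {\it scale} if $s=0$, or if $s\le\lceil L\rceil$ is an integer and $s/L$ has a positive limit. Divide the positions into consecutive {\it blocks} of $2^s$, the last possibly shorter. Let $G_s$ be the subgroup preserving each block and $U_s$ its uniform law. Note that $\log|G_s|=ns-O(n)$. The {\it class} of card $a$ at time $t$ consists of the cards with the same initial block and the same first $t$ labels as $a$. It occupies an interval of positions, whose length we call $n_t(a)$.

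\begin{lemma}\label{even}
In a perturbed run, $\E\sum_a\log^+(n_t(a)/2^{s-t})=o(nL)$ uniformly for $t\le s$.
\end{lemma}

\begin{proof}
Fix $\delta>0$, and let $u_a$ count the times $t$ with $n_{t-1}(a)\ge L$ and $n_t(a)>2^{\delta-1}n_{t-1}(a)$. By (iii) and the law of large numbers on each class, $\E\sum_au_a=o(nL)$. Also $\log^+(n_t(a)/2^{s-t})\le\log L+\delta t+u_a$. Now let $\delta\to0$.
\end{proof}

Call a nonnegative measure {\it flat} if for each $\eta>0$ there is a $c>0$ such that the set where its density exceeds $n^{\eta n}$ has mass at most $n^{-cn}$. Flatness passes to smaller measures and to convolutions with probability measures.

\begin{cor}\label{flat}
Let $s\le L$ be a scale. Then $P^{*k}*U_s$ is flat for $k\ge(L-s)/h$, and $U_s*P^{*k}$ is flat for $k\ge s+(L-s)/h$.
\end{cor}

\begin{proof}
It suffices to take the least $k$. Suppose that along a subsequence the set $E$ where the density exceeds $n^{\eta n}$ has mass $n^{-o(n)}$. Conditioning on $E$ gives a perturbed run, and $|E|\le n!\,n^{-\eta n}$.

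In the first case $E$ is a union of cosets $xG_s$. By Proposition \ref{transport} the last $L-s$ columns have entropy $n(L-s)-o(nL)$. The coset $X_kG_s$ determines these columns up to $O(n)$ bits. Indeed, reveal the counts in (ii). If block $i$ meets $c_i$ strings, the remaining cost is at most $\sum_i2^s\log c_i\le2^s\sum_ic_i=O(n)$. But $E$ contains only $2^{n(L-s)-\eta nL+O(n)}$ cosets, a contradiction.

In the second case $E$ is a union of cosets $G_sx$, so after conditioning $X_0$ is still uniform on $G_s$ and independent of the words. Given the words, the first $s$ columns have entropy at least $\log|G_s|-\E\sum_a\log n_s(a)=ns-o(nL)$, by Lemma \ref{even}. Proposition \ref{transport} and (ii) give $H(X_k)=nL-o(nL)$, again a contradiction.
\end{proof}

For $\alpha>0$ let $Q_s^\alpha$ be the sum of the central idempotents of $G_s$ belonging to its irreducible representations of dimension at most $n^{\alpha n}$. We regard it as a signed measure on $S_n$. Its Fourier transforms are orthogonal projections. Since $G_s$ has at most $2^n$ irreducible representations,
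\begin{equation}\label{Qbound}
|Q_s^\alpha|\le n^{3\alpha n}U_s .
\end{equation}

\begin{prop}\label{high}
For each scale $s>0$ and each $\alpha>0$ there is a $c>0$ such that every Fourier transform of $P^{*s}-Q_s^\alpha*P^{*s}$ has norm at most $n^{-cn}$.
\end{prop}

\begin{proof}
First consider a perturbed run with $X_0\in G_s$ and $H(X_0)/(ns)\to1-D$, where $D>0$. We claim that
\begin{equation}\label{gain}
\liminf H(X_s)/(ns)\ge1-D+(D/2)^{1/h}.
\end{equation}
Let $W$ be the first $t$ columns and $Y_a=X_t(a)\bmod2^{s-t}$. Since $W$ determines the interval occupied by each class, Lemma \ref{even} gives $H(X_t\mid W,Y)=o(nL)$. By (i), $H(Y\mid W)\ge H(X_0)-H(W)-o(nL)$. Let $1-D+z(x)$ be a subsequential limit of $H(W)/(ns)$ at $t=xs$. Lemma \ref{many} gives
\[ z'\ge h-\frac{(1-h)z}{1-x},\qquad z(0)=D-1. \]
Integrating, $z(x)(1-x)^{h-1}\ge D-(1-x)^h$. At $1-x=(D/2)^{1/h}$ this reads $z\ge(D/2)^{1/h}$. Now (ii) and (i) give (\ref{gain}).

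For $s$ shuffles, the table of class sizes determines the coset $G_sx$ of the resulting permutation $x$, and there are $2^{O(n)}$ tables. So $P^{*s}$ is a sum of $2^{O(n)}$ measures $T*\delta_x$, one for each table, with $T$ a subprobability measure on $G_s$. Fix one, let $\check T(y)=T(y^{-1})$, and put $A=(T*\check T)^{*r}$ with $r>(\alpha/4)^{-1/h}$. Let $E$ be the set where $A>n^{\alpha n/2}/|G_s|$.

We claim that $A(E)\le n^{-c'n}$ for some $c'>0$, uniformly in the table. If not, take $2r$ groups of $s$ words and multiply the resulting permutations, inverting every second one. Condition on each group having the given table and on the product lying in $E$. Along a subsequence this event has probability $n^{-o(n)}$. The product then has entropy at most $ns-\alpha nL/2$. By (i), each of the $r$ uninverted groups is a perturbed run starting in $G_s$ with $D\ge\alpha/2$. By (\ref{gain}) each lowers $D$ by at least $(\alpha/4)^{1/h}$, which is impossible.

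On an irreducible representation of $G_s$ of dimension greater than $n^{\alpha n}$, Plancherel's formula for $A1_{E^c}$ now gives $\|\hat T\|^{2r}=\|\hat A\|\le n^{-c'n}+n^{-\alpha n/4}$. Summing over the tables proves the proposition.
\end{proof}

\section{Following Small Sets of Cards}\label{ssets}

This section bounds the chance that a sparse set of cards lands in prescribed positions. Only $O(L/p)$ shuffles are used, however small $h$ is, because cards that are far apart receive nearly independent labels.

Call a word {\it regular} if every interval of length $\ell$ contains $\ell/2\pm L\sqrt\ell$ zeros. By Azuma's inequality a Markov word is regular, even with half this error, with probability $1-e^{-\Omega(L^2)}$. Fix $0<\theta\le1/1000$. A {\it period} consists of $D=\lfloor(1-\theta)L\rfloor$ consecutive shuffles.

\begin{lemma}\label{geom}
In a period with regular words, two cards at bounded distance that receive different labels are sent to cyclic distance at least $n/3$. Two cards that are ever at cyclic distance at least $n^{1-\theta/2}$ remain at cyclic distance at least $n^{\theta/2}/4$. Each string of $D$ labels is received by at least $n^\theta/4$ cards.
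\end{lemma}

\begin{proof}
Position $x$ goes to $(x+nw_x)/2+O(L\sqrt n)$, which gives the first claim. Suppose two cards are at cyclic distance $\ell$. After a shuffle, the length of either arc between them is at least a count of specified letters in one or two intervals of total length at least $\ell$. So it is at least $\ell/2-2L\sqrt\ell$, which exceeds $(1-1/L)\ell/2$ when $\ell\ge n^{\theta/4}$. The same estimate applies to the number of cards with a given string. Iterate.
\end{proof}

We also use a smoothing fact. If $N$ is the number of zeros in an interval of length $\ell$, conditioned on its two end letters, then
\begin{equation}\label{shift}
\|{\rm law}(N)-{\rm law}(N+j)\|_{TV}=O(|j|/\sqrt\ell).
\end{equation}
Indeed, given every second letter the others are independent and nondegenerate. Their sum is unimodal with atoms $O(\ell^{-1/2})$.

\begin{lemma}\label{two}
Let $B$ have law $P^{*2\lceil L\rceil}$. The total variation distance between $(B(x_1),B(x_2))$ and a pair of independent uniform positions, averaged over all $x_1,x_2$, is at most $n^{-0.09}$.
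\end{lemma}

\begin{proof}
We couple the motions of two independent uniform pairs $x$ and $x'$. Each pair remains uniform. So at each step, except with probability $O(n^{-0.1})$, each pair cuts the deck into three gaps of length at least $n^{0.9}$. For $\lceil L\rceil$ steps couple the words so that $w_{x_i}=w'_{x_i'}$ for $i=1,2$, which fails with negligible probability. By regularity we then have $|x_i-x_i'|\le n^{0.6}$.

In each remaining step we halve both differences, rounding toward zero. Take $w'=w$ outside the intervals of radius $2n^{0.6}$ about $x_1$ and $x_2$. Inside them, couple the conditional laws so that again the labels agree. The new differences miss their targets by $O(n^{0.31})$, by amounts that depend only on the letters in these two intervals. Now take an interval of length $n^{0.9}/2$ in the middle of each gap. By (\ref{shift}) we can recouple their interiors so that $w'$ has $z_0,z_1,z_2$ more zeros there than $w$, for any prescribed $z_i=O(n^{0.31})$, with failure probability $O(n^{-0.14})$. The upper card moves by $z_0$ or $z_1+z_2$, and the lower by $z_0+z_1$ or $z_2$, according as its label is 0 or 1. In all four cases both targets can be met. After $\lceil L\rceil$ such steps the pairs coincide, and the total failure probability is $O(Ln^{-0.1})$.
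\end{proof}

Fix a large integer $g$. For each shuffle choose a uniform residue modulo $g$, call the positions with this residue {\it posts}, and cut the deck into {\it cells} just before each post. The {\it record} $\omega$ consists of the residues, the letters at the posts, and the number of zeros in each cell. Given $\omega$, the cells act independently, each by a random bijection onto a fixed set of positions. With probability $1-o(1)$ the record is regular, meaning that all words consistent with it are regular.

Call position $x$ {\it fair} in a shuffle if both values of $w_x$ have probability at most $2^{\theta-1}$ given $\omega$. Each position is unfair with probability at most $\xi(g)$, where $\xi(g)\to0$ as $g\to\infty$. To see this, we may assume that $x$ is more than $\sqrt g$ from every post. Words conditioned on $w_x=0$ and on $w_x=1$ can be coupled to agree beyond distance $g^{1/8}$ from $x$, with probability tending to 1. By (\ref{shift}) the difference in their counts can be absorbed elsewhere in the cell. So the two conditional laws of the record are close in total variation.

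Now condition on $\omega$ and on the trajectories of some set of cards. The cells remain independent, so any further card moves by doubly stochastic matrices on the unoccupied positions. Call a step of this card {\it spoiled} if its position is unfair or its cell contains one of the given cards.

\begin{lemma}\label{path}
For a regular record, the conditional probability of moving from a given position to another in one period, with at most $x$ spoiled steps, is at most $2^{x+2}n^{-1+2\theta}$.
\end{lemma}

\begin{proof}
The chance of following a given string of labels with at most $x$ spoiled steps is at most $2^{-(1-\theta)(D-x)}$. It remains to see that at most two strings can lead to a given position. Compare two sequences of words with record $\omega$. A discrepancy $j$ in an endpoint of the interval occupied by a string becomes at most $g+j/2+L\sqrt j$ after one shuffle, so it never exceeds $25L^2$. By Lemma \ref{geom} these intervals have length at least $n^\theta/4$.
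\end{proof}

\begin{lemma}\label{buffer}
There is an absolute $C_0$ such that the following holds for large $g$. Let $K$ be the transition matrix of one card over $\lceil C_0L\rceil$ shuffles, given $\omega$, and let $J$ have all entries $1/n$. Then $\|K-J\|\le n^{-3}$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
A card has $\theta L$ or more unfair steps in a period with probability at most $2^L\xi(g)^{\theta L}\le n^{-3}$. By Markov's inequality and Lemma \ref{path}, with probability $1-o(1)$ all entries of the transition matrix of a period are at most $n^{-1+4\theta}$. Let $K_1,K_2$ be two such matrices, for periods separated by the $B$ of Lemma \ref{two}. Then
\[ n(K_1BK_2)(x,y)-1=\frac1n\sum_z nK_1(x,z)\,\bigl(nK_2(B(z),y)-1\bigr). \]
By Lemma \ref{two} this has second moment $O(n^{16\theta-0.09})$. So $\E\|K_1BK_2-J\|_{HS}^2\le n^{-0.07}$. By Jensen's and Markov's inequalities, $\|K_1\E(B\mid\omega)K_2-J\|\le n^{-0.02}$ with probability $1-o(1)$. Repeat 150 times.
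\end{proof}

\begin{prop}\label{sparse}
There is an absolute $C_1$ such that for each $\theta$ there are $g$, $\gamma>0$, $k\le C_1L/p$, and an event $\G$ of probability $1-o(1)$ for $k$ shuffles, with the following property. For each record $\omega$ consistent with $\G$, all one-card transition probabilities are at most $(1+n^{-2})/n$. Moreover, for each set $A$ of $j\le\gamma n$ cards and each list $y$ of positions,
\[ \Pr(X_k|_A=y,\ \G\mid\omega)\le n^{-j}M_j,\qquad\mbox{where } M_j=n^{6\theta j}(n/j)^{j/10}. \]
\end{prop}

\begin{proof}
Use $r=\lceil60/p\rceil+1$ periods, each followed by a buffer of $\lceil C_0L\rceil$ shuffles. The event $\G$ requires a regular record, the conclusion of Lemma \ref{buffer} for each buffer, and (\ref{mom}) and (\ref{spec}) below. The one-card bound is then immediate.

{\it Step 1: unfair steps and long encounters.} Call a step of card $a$ slow if, $R$ shuffles earlier in the same period, some card was within distance $g$ of $a$ and has received the same labels as $a$ ever since. The distance between two such cards never increases, and in one step it is unchanged with probability at most $1-p$. So given the past $R$ shuffles earlier, a step is slow with probability at most $2gR^g(1-p)^{R-g}\le e^{-pR/4}$, for large $R$.

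Let $x_{a,i}$ be the number of unfair steps plus the number of slow steps of $a$ in period $i$. Separate the two kinds of step by the Cauchy-Schwarz inequality, and the residue classes of times modulo $R$ by H\"older's inequality. Given the earlier shuffles,
\[ \E e^{px_{a,i}/8}\le(1+\xi(g))^{D/2}\,2^{(D/R+1)/2}\le n^{\theta/(2r)} \]
if $g$ and then $R$ are large. Let $x_a$ be the second smallest of the $x_{a,i}$. Since $(r-1)p/8\ge10\ln2$, we get $\E2^{10x_a}\le rn^{\theta/2}$. So with probability $1-o(1)$,
\begin{equation}\label{mom}
\sum_a2^{10x_a}\le n^{1+\theta}.
\end{equation}
By Jensen's inequality this gives $\sum_{a\in A}x_a\le(j/10)(\log(n/j)+\theta L)$ for every $A$ of size $j$.

{\it Step 2: the graph of encounters.} Let $\Gamma_i$ be the adjacency matrix of the graph joining two cards if they are within distance $g$ just before some shuffle of period $i$. Its degrees are at most $\Delta=2gL$. We claim that for regular words the columns of $\Gamma_i^4$ have Euclidean norm at most $L^{2.1}$.

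Mark each edge with the last time $t\in\{0,\ldots,D-1\}$ at which its cards are within distance $g$. A card has at most $2g$ edges with each mark. Let $S$ be a set of at most $L^{12}$ cards. By Lemma \ref{geom} at time $t+1$, an edge in $S$ with mark $t<D-1$ joins different components of the graph formed by the edges in $S$ with larger marks. Direct it away from the smaller component, which at least doubles when the edges marked $t$ are added. Direct the edges marked $D-1$ arbitrarily. All out-degrees are at most $\Delta'=2g(1+\log|S|)$, so the restriction of $\Gamma_i$ to $S$ has norm at most $2\sqrt{\Delta\Delta'}\le L^{0.51}$. Splitting a vector $f$ into its $L^{10}$ largest coordinates and the rest gives
\[ \|\Gamma_if\|_2\le L^{0.51}\|f\|_2+\Delta L^{-5}\|f\|_1. \]
Four applications prove the claim.

{\it Step 3: two periods are nearly independent.} Let $i<i'$. Let $B$ be the permutation matrix of the buffer after period $i$, and $K=\E(B\mid\omega)$. Let $A_1$ be $\Gamma_i^4$ indexed by positions at the start of this buffer, and $A_2$ be $\Gamma_{i'}^4$ indexed by positions at its end. Condition on $\omega$ and on all words outside the buffer, which fixes $A_1$ and $A_2$.

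Revealing the cells of the buffer in time order writes $A_1(B-K)A_2$ as a sum of martingale differences $A_1B_{<t}\,Z\,K_{>t}A_2$. Here $B_{<t}$ is the product of the earlier steps, $K_{>t}$ is the mean of the later ones, and $Z$ has norm at most 2 and is supported on the inputs and outputs of one cell. The columns of $A_1B_{<t}$ and the rows of $K_{>t}A_2$ have norm at most $L^{2.1}$. So each difference has norm $O(L^{4.2})$. The cells of one shuffle have disjoint inputs and disjoint outputs, so each shuffle contributes $O(L^{4.2}\Delta^8)$ to either quadratic variation. By (C) with $V=O(L^{13.2})$, we have $\|A_1(B-K)A_2\|\le L^{7.5}$ with probability $1-o(1)$. By Lemma \ref{buffer}, it follows that simultaneously for all sets $A$,
\begin{equation}\label{spec}
\langle\Gamma_i^41_A,\Gamma_{i'}^41_A\rangle\le\Delta^8|A|^2/n+2L^{7.5}|A|.
\end{equation}

{\it Step 4: few cards are crowded twice.} Say that $a\in A$ is crowded in period $i$ if it has at least $\theta L/R$ neighbors in $A$. For a small $\beta>0$, repeatedly delete from $A$ a card with fewer than $\beta L$ remaining neighbors, and call what is left the core. At most $\beta Lj$ edges are deleted, so at most $2\beta Rj/\theta$ crowded cards lie outside the core. On the core, $\Gamma_i^41_A\ge(\beta L)^4$. By (\ref{spec}) the cores of two periods share at most $((2g/\beta)^8\gamma+o(1))j$ cards. Choose $\beta$ and then $\gamma$ so that at most $\theta j$ cards are crowded in more than one period.

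{\it Step 5: conclusion.} Reveal the trajectories of the cards of $A$ one at a time. By Lemma \ref{geom}, the times in a period at which two cards are within distance $g$ form an interval, and all but the first $R$ of them are slow. So on $\G$, all but $\theta j$ cards $a$ have a period with at most $x_a+\theta L$ spoiled steps. There are at most $n^{\theta j/2}$ ways to specify the exceptional cards, and for each other card such a period and its number of spoiled steps. For each specification apply Lemma \ref{path} to each non-exceptional card. The bound persists until time $k$ because the later steps are doubly stochastic. Multiplying and using Step 1 gives
\[ n^{\theta j/2}\cdot n^{\theta j}\cdot(4n^{-1+3\theta})^j\cdot(n^{1+\theta}/j)^{j/10}\le n^{-j}M_j. \]
\end{proof}

\section{Representations of Small Dimension}\label{srep}

A {\it trimming} of $P^{*k}$ is a measure $\nu$ of mass $1-o(1)$ with $0\le\nu\le P^{*k}$. The aim of this section is the following.

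\begin{prop}\label{low}
There are an absolute $C_2$, an $\alpha_0=\alpha_0(p)>0$, and a trimming $\nu$ of $P^{*k}$ with $k\le C_2L/p$, such that $\|\hat\nu(\lambda)\|\le d_\lambda^{-4}$ whenever $d_\lambda\le n^{\alpha_0n}$.
\end{prop}

Let $\nu_1$ be the trimming obtained by restricting to the event $\G$ of Proposition \ref{sparse}. We pass from probabilities to operator norms by counting multiplicities, in the manner of Sarnak and Xue \cite{SX}. The {\it level} of $\lambda$ is $n$ minus the length of its longest row or column.

\begin{lemma}\label{level}
If $\theta\le\delta/200$ and $\lambda$ has level $m\le n^{1-\delta}$, then $\|\hat\nu_1(\lambda)\|\le d_\lambda^{-1/8}$.
\end{lemma}

\begin{proof}
Assume $m\ge1$. It suffices to bound the measure $\nu_\omega=\Pr(X_k=\cdot\,,\G\mid\omega)$ for each $\omega$. Take two runs that are independent given $\omega$, with events $\G,\G'$, and let $F$ be the number of cards with the same final position in both. Put $u=\lfloor m(n/m)^{1/3}\rfloor$.

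Call a set linked if, in the first run, each of its cards shares a cell with another of its cards at some time. A linked set of size $j$ has a dominating subset of size at most $j/2$, in a graph of degree at most $gk$. So there are at most $(2en/j)^{j/2}(egk)^j\le(n/j)^{j/2}n^{\theta j}$ linked sets of size $j$.

Split a set of $u$ cards into its largest linked subset and the rest. The latter cards use cells of their own, so each contributes a factor at most $(1+n^{-2})/n$ to the chance of agreement. For the linked subset apply Proposition \ref{sparse} to the second run. With $(F)_u$ the falling factorial, this gives
\[ \E[(F)_u;\G,\G'\mid\omega]\le2\sum_{j\le u}\Bigl[\frac un\Bigl(\frac nj\Bigr)^{3/5}n^{7\theta}\Bigr]^j\le2\sum_j2^{-j}(m/j)^{3j/5}\le4e^m. \]
The left side equals $\sum_\mu c_\mu\|\hat\nu_\omega(\mu)\|_{HS}^2$, where $c_\mu$ is the multiplicity of $\mu$ in the action on ordered $u$-tuples. If $\lambda=(n-m,\bar\lambda)$, then $c_\lambda=\binom umd_{\bar\lambda}$ and $d_\lambda\le\binom nmd_{\bar\lambda}$. Hence $c_\lambda\ge4e^md_\lambda^{1/4}$, as required. For the transposed shape insert the sign of the relative permutation, which can only lower the expectation.
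\end{proof}

Say that a shape has {\it rank} at most $K$ if it lies in the union of the first $K$ rows and the first $K$ columns. A function on $S_u$ has rank at most $K$ if it is a sum of matrix coefficients of such shapes. By the branching rule, this property survives fixing the image of one point.

\begin{lemma}\label{mult}
Let $F$ have rank at most $K$, let $A$ be a $u\times u$ matrix, and let $\pi\in S_u$ be uniform. Then
\[ \Bigl|\E\Bigl[|F(\pi)|^2\sum_aA(a,\pi(a))\Bigr]\Bigr|\le(2K+1)^2\|A\|\,\E|F|^2. \]
\end{lemma}

\begin{proof}
Write $F=\sum F_\mu$ with $F_\mu=\tr(\Theta_\mu\rho_\mu)$, so that $\|F_\mu\|_2^2=\|\Theta_\mu\|_{HS}^2/d_\mu$. The sum over $a$ is $\tr(A^T\rho)$, where $\rho$ is the permutation representation. Decompose $\rho\otimes\rho_\mu$ by isometric embeddings $\iota$ of irreducible representations $\rho_{\mu'}$. Then
\[ \tr(A^T\rho)F_\mu=\sum_\iota\tr\bigl(\iota^*(A^T\otimes\Theta_\mu)\iota\,\rho_{\mu'}\bigr). \]
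By Schur's lemma the partial trace of $\iota\iota^*$ over the first factor is $(d_{\mu'}/d_\mu)I$. So each term has $L^2$ norm at most $\|A\|\,\|F_\mu\|_2$. The left side of the lemma is therefore at most $\|A\|\sum c_{\mu\mu'}\|F_\mu\|_2\|F_{\mu'}\|_2$, where $c_{\mu\mu'}$ is the multiplicity of $\mu'$ in $\rho\otimes\rho_\mu$. This multiplicity counts the ways to reach $\mu'$ from $\mu$ by removing a box and adding a box. So $c$ is symmetric, with row sums at most $2K(2K+1)$.
\end{proof}

The next proof reveals trajectories one at a time, as in Morris's work on the Thorp shuffle \cite{Mor}. The division of the cards into eight sets is taken from OpenAI \cite{OA}.

\begin{lemma}\label{rank}
There are $\kappa=\kappa(p)\in(0,\frac14)$ and a trimming $\nu_2$ of $P^{*k}$, with $k\le(72C_1+1)L/p$, such that for all $\lambda$ of rank at most $2n^\kappa$ and all unit vectors $v,v'$,
\[ \sum_x\nu_2(x)|\langle v,\rho_\lambda(x)v'\rangle|\le\exp(n^{1-\kappa})\,d_\lambda^{-1/4}. \]
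\end{lemma}

\begin{proof}
Take $\theta=1/1000$, and let $Y$ be a product of 72 independent samples from $\nu_1$, normalized. By Lemma \ref{level} its Fourier transforms at levels $1,\ldots,\sqrt n$ have norm at most $d_\lambda^{-8}$. By Fourier inversion and (A), the restriction of $Y^{-1}$ to any $\sqrt n$ or fewer positions has density $1\pm n^{-3}$ with respect to the uniform law. Precede and follow $Y$ by a window of $s=\lfloor L/10\rfloor$ shuffles. The product has law at most $(1+o(1))P^{*k}$.

{\it Step 1: switches.} In each shuffle of a window, cut the positions into groups of four with a uniform offset. Call a group a switch if its outer letters agree and its middle letters differ. Exchanging the middle letters preserves the probability of the word and only exchanges the destinations of two cards. Reveal $Y$ and everything in the windows except the order of the middle letters in the switches. These orders are independent fair coins. Except with negligible probability, all words consistent with the revealed data are regular.

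Divide the cards at random into eight sets of nearly equal size, and let $B$ be one of them. Reveal the trajectories of the cards outside $B$ in random order. Consider a stage at which the set $V$ of unrevealed cards has size $u$. Call a switch active if no revealed card has used it. The active switches remain independent and fair. Call a path good if it meets at least $\beta L$ active switches in each window, where $\beta=p^2(1-p)/500$.

The next card has a good path with probability $1-n^{-\Omega(1)}$. Indeed, it is a uniform card, so it comes within three places of an end of the deck with probability $O(L/n)$. Elsewhere it meets a switch at each step with conditional probability $p^2(1-p)$. Its partners in one window are distinct by Lemma \ref{geom}. Finally, the rest of $V$ is a uniform set of density at least $1/9$, independent of the words.

The conditional probabilities of going from $a\in V$ to a free position $y$ by a good path form a $u\times u$ matrix $K_1YK_2$, where $Y$ is restricted to the free positions. The matrices $K_1,K_2$ have row and column sums at most 1. Their entries are at most $n^{-\beta}$, since by Lemma \ref{geom} paths that separate in a window do not meet again. With $J$ the matrix of entries $1/u$, put $A=K_1(Y-J)K_2$. Then
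\begin{equation}\label{kernel}
(K_1YK_2)(a,y)\le1/u+A(a,y).
\end{equation}

{\it Step 2: $A$ is small.} Fix $V$ and the words of both windows. Suppose first that $Y$ is uniform. The matrix $K_2$ depends only on the set of free positions after $Y$, and given this set $Y$ is a uniform bijection. Apply (D) to the products of the columns of $K_1$ with the centered rows of $K_2$. Both parameters in (D) are $O(n^{-\beta})$, so $\|A\|\le n^{-\beta/3}$ except with probability $\exp(-n^{\Omega(1)})$. Thus $Z=\tr(AA^T)^q$ has mean $O(n^{-2})$ for $q=\lceil5/\beta\rceil$.

Now return to the true $Y$. At most $2^s$ switches can be reached from position $z$ in the second window. So row $z$ of $K_2$ depends on $Y^{-1}$ at no more than $2^{s+2}$ fixed positions, including $z$. Expanding $Z$ gives terms that each depend on $Y^{-1}$ at fewer than $\sqrt n$ fixed positions. The absolute values of these terms sum to at most $4^qn$, since $\|K_1(Y+J)K_2\|\le2$. Hence $\E Z=O(n^{-2})$ for the true $Y$ as well. So $\|A\|\le n^{-1/(2q)}$ with probability $1-O(1/n)$.

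Say that a stage fails if regularity fails, if $\|A\|>n^{-1/(2q)}$, or if the path is not good. For some $c>0$, with probability $1-o(1)$, at most $n^{1-c}$ stages fail for each of the eight choices of $B$. Restricting to this event and rescaling by $1-o(1)$ defines $\nu_2$.

{\it Step 3: a supermartingale.} Restrict $\rho_\lambda$ to the product of the symmetric groups of the eight sets. Each irreducible constituent has a factor of dimension at most $d_\lambda^{1/8}$. So $v$ is a sum of eight orthogonal vectors $v_B$, where $v_B$ involves only representations of the group of $B$ of dimension at most $d_\lambda^{1/8}$.

Fix $B$ and put $F(x)=\langle v_B,\rho_\lambda(x)v'\rangle$. Let $\Phi$ be the mean of $|F|^2$ over all permutations that agree with the final positions revealed so far. Initially $\Phi\le1/d_\lambda$. A stage multiplies $\Phi$ by at most $n$, and the next card is uniform in $V\setminus B$. Apply (\ref{kernel}), and Lemma \ref{mult} with the rows of $A$ in $B$ set to zero. The next value $\Phi'$ satisfies
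\[ \E[\Phi';\mbox{the stage does not fail}\mid\mbox{past}]\le\Bigl(1+\frac u{|V\setminus B|}(4n^\kappa+1)^2n^{-1/(2q)}\Bigr)\Phi. \]
Weight each failure by $n^{-2}$, so that failures add at most $1/n$ to this factor, and multiply over the stages. For small $\kappa$, the final value of $\Phi$ has integral at most $\exp(n^{1-2\kappa})/d_\lambda$ over the event defining $\nu_2$.

At the end only the cards of $B$ are unplaced. As a function of their order, $F$ lies in a translation invariant space of dimension at most $e^{O(\sqrt n)}d_\lambda^{1/4}$. So $|F|^2$ is at most this dimension times $\Phi$. The Cauchy-Schwarz inequality and a sum over $B$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{low}]
Put $\epsilon=1/200$ and take $\ell$ from (B). Put $K=\lceil n^\kappa\rceil$ and $\delta=\epsilon\kappa/(10(\ell+3))$, and define $\nu_1$ with $\theta=\delta/200$. We show that whenever $d=d_\lambda\le n^{\alpha_0n}$, one of $\hat\nu_1(\lambda),\hat\nu_2(\lambda)$ has norm at most $d^{-1/60}$. Then $\nu=(\nu_1*\nu_2)^{*240}$ works. By Lemma \ref{level} we may assume that the level exceeds $n^{1-\delta}$.

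Note that $\log d$ is at least a constant times the level. If all rows and columns are shorter than $n/10$, this follows from the hook formula. If, say, $\lambda_1\ge n/10$, it follows from $d\ge\binom{\lambda_1}j$, with $j$ the smaller of the level and $\lfloor n/100\rfloor$. So $\Delta=\log d/\log K$ satisfies $n^{1-2\delta}\le\Delta\le\alpha_0n/\kappa$.

Let $\lambda^0$ consist of the first $K$ rows and the first $K$ columns of $\lambda$. The other boxes form a shape $\lambda^1$, of size $m$ say. Write $d_0,d_1$ for the two dimensions. Then $\lambda$ occurs in the representation induced from $\lambda^0\otimes\lambda^1$, so $d\le\binom nmd_0d_1$. The hooks of $\lambda^1$ have length at most $2n/K$, so $d\ge d_1\ge K^{m/2}$ if $m\ge n^{1-\kappa/4}$. In all cases, therefore, $m\le2\Delta$. Choose $\alpha_0$ so that $(\ell+3)\Delta\le\min(\gamma,\frac12)n$. By the choice of $\delta$, each of
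\[ \binom nm,\qquad\exp(n^{1-\kappa}),\qquad e^{2K\ell},\qquad\max_{j\le(\ell+3)\Delta}M_j \]
is at most $d^\epsilon$.

{\it Case 1: $d_1\le d^{1/20}$.} Split vectors of the induced representation according to a basis of $\lambda^1$, and split the first vector also according to the $m$-subset. This bounds a matrix coefficient of $\lambda$ in absolute value by a sum of $\binom nmd_1^2$ absolute values of matrix coefficients of the representation induced from $\lambda^0\otimes({\rm trivial})$, with vectors of norm at most 1. By Pieri's rule the constituents of the latter have rank at most $K+1$ and dimension at least $d_0$. Lemma \ref{rank} gives
\[ \|\hat\nu_2(\lambda)\|\le d^{2\epsilon}d_1^2d_0^{-1/4}\le d^{3\epsilon-1/4}d_1^3\le d^{-1/60}. \]

{\it Case 2: $d_1>d^{1/20}$.} The representation induced from $\lambda^0$ on $S_{n-m}$ contains $\lambda$ with multiplicity $d_1$. Hence
\[ d_1\|\hat\nu_1(\lambda)\|_{HS}^2\le\sum_{x,x'}\nu_1(x)\nu_1(x')\sum_z\chi_{\lambda^0}(xx'^{-1}\setminus z), \]
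where $z$ runs over ordered $m$-tuples of fixed points of $xx'^{-1}$, which are deleted. Suppose that what remains has $N$ cycles shorter than $\ell$. A shape of rank at most $K$ has at most $2K$ rim hooks of each length. So if $N\le\lceil\Delta\rceil$, the Murnaghan-Nakayama rule and (B) bound the character by $(2K)^Nd^\epsilon$. Otherwise use $d_0\le K^\Delta$. Either way the character is at most $d^\epsilon\sum_{i\le\lceil\Delta\rceil}\binom Ni(2K)^i$.

Fix $x'$. Specifying $z$ and $i$ short cycles prescribes $x$ on $j\le(\ell+3)\Delta$ cards. There are at most $\ell^i$ lists of cycle lengths and at most $n^j$ ways to fill in each, and every set of cycles is listed at least $i!$ times. Proposition \ref{sparse} gives
\[ d_1\|\hat\nu_1(\lambda)\|^2\le d^{2\epsilon}\sum_i(2K\ell)^i/i!\le d^{3\epsilon}, \]
so $\|\hat\nu_1(\lambda)\|\le d^{-1/60}$.
\end{proof}

\section{Bounding the Time to Uniform}\label{stime}

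This section proves Theorem \ref{main}. Call a signed measure {\it $c$-tame} if it is within $n^{-cn}$, in the norm $\|\cdot\|_1$, of a signed measure $F$ with $\|\hat F(\lambda)\|\le d_\lambda^{-4}$ for all $\lambda$. By (A), the density of such an $F$ is at most 3 in absolute value. Convolution on either side with a probability measure preserves $c$-tameness. By (\ref{Qbound}), convolution with $Q_s^\alpha$ lowers $c$ by at most $3\alpha$.

Flatness lets us discard a small mass, but $\|Q_s^\alpha\|_1$ may be far larger than the reciprocal of that mass. The next lemma shows that the discarded part stays small nonetheless.

\begin{lemma}\label{pos}
Suppose that $0\le f_1\le f$ and that $f*Q_s^{2\alpha}$ is $c$-tame, where $7\alpha\le c$. Then $\|f_1*Q_s^\alpha\|_1\le2\|f_1\|_1^{1/2}$. The same holds with both convolutions on the left.
\end{lemma}

\begin{proof}
For a function $t$ with values in $[-1,1]$ put $\psi(x)=\sum_yQ_s^\alpha(y)t(xy)$. We must bound $\sum_xf_1(x)\psi(x)$. The function $\psi$ is an orthogonal projection of $t$, so $\psi^2$ has mean at most 1. Also $|\psi|\le n^{3\alpha n}$. On each coset $xG_s$, the function $\psi^2$ involves only tensor products of two representations of dimension at most $n^{\alpha n}$. So it is fixed by the projection $Q_s^{2\alpha}$, and
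\[ \sum_xf(x)\psi(x)^2=\sum_x(f*Q_s^{2\alpha})(x)\psi(x)^2\le3+n^{(6\alpha-c)n}\le4. \]
Now apply the Cauchy-Schwarz inequality.
\end{proof}

Let $\nu$ be as in Proposition \ref{low}. We consider trimmings of $P^{*k}$ of the form
\[ f=P^{*a}*\nu*P^{*b},\qquad a\ge\lceil L\rceil. \]
Say that ${\rm Right}(s,k)$ holds if there are such an $f$ and a $c>0$ for which $f*Q_s^\alpha$ is $c$-tame for every fixed $\alpha\in(0,c]$. Define ${\rm Left}(s,k)$ in the same way with $Q_s^\alpha*f$. Informally, the deck is mixed if final (respectively initial) positions are observed only to within $2^s$. Both statements persist when $k$ increases, by adding shuffles on the other side.

\begin{prop}\label{zig}
Let $s'\le s\le L$ be scales.
\begin{enumerate}
\item ${\rm Right}(s,k)$ holds for $k\ge(L-s)/h+(1+C_2/p)L+2$.
\item Let $s>0$ and $k\ge(L-s')/h+s$. Then ${\rm Right}(s,k)$ implies ${\rm Left}(s',k+s)$, and ${\rm Left}(s,k)$ implies ${\rm Right}(s',k+s)$.
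\end{enumerate}
\end{prop}

\begin{proof}
If $g*U_s$ is flat and $\eta>0$, then separating the cosets of large density writes $g=g_0+g_1$ with $g_0,g_1\ge0$. Here $g_0*U_s$ has density at most $n^{\eta n}$, and $\|g_1\|_1\le n^{-c_2n}$ with $c_2=c_2(\eta)>0$. The same is true on the left. We call this splitting $g$.

For part 1, Proposition \ref{high} at scale $\lceil L\rceil$ gives $\|\hat P(\lambda)^a\|\le n^{-c_1n}$ whenever $d_\lambda>n^{\alpha_0n}$. Take $b\ge(L-s)/h$, and use Corollary \ref{flat} to split $g=P^{*b}$ with $\eta=c_1/4$. The contribution of $g_1$ to $f*Q_s^\alpha$ has norm at most $n^{(3\alpha-c_2)n}$. The part of $P^{*a}*\nu*g_0*Q_s^\alpha$ with $d_\lambda>n^{\alpha_0n}$ has norm at most $n^{(3\alpha+\eta-c_1)n}$, by (\ref{planch}) and (\ref{Qbound}). By Proposition \ref{low} the remaining part can serve as $F$. This proves part 1.

Suppose that $f$ and $c$ witness ${\rm Right}(s,k)$. Put $Q=Q_s^{c/7}$, $T=P^{*s}$, and $Q'=Q_{s'}^\alpha$. Let $c_1$ be the constant of Proposition \ref{high} for $T-Q*T$. By Corollary \ref{flat}, $U_{s'}*f$ is flat. Split $f$ accordingly with $\eta=c_1/4$. Then
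\[ Q'*f*T=Q'*f*Q*T+Q'*f_0*(T-Q*T)+Q'*(f_1-f_1*Q)*T. \]
The first term is $(c-3\alpha)$-tame. The second has norm at most $n^{(3\alpha+\eta-c_1)n}$, by (\ref{planch}). The third has norm at most $3n^{(3\alpha-c_2/2)n}$, by Lemma \ref{pos}. None of $c,c_1,c_2$ depends on $\alpha$. So $f*T$ witnesses ${\rm Left}(s',k+s)$.

Finally, write a witness of ${\rm Left}(s,k)$ as $T*g$, which is possible since $a\ge s$. Define $Q,Q',c_1$ as before. Since $g\le P^{*(k-s)}$, the measure $g*U_{s'}$ is flat. Split $g$ and write
\[ T*g*Q'=Q*T*g*Q'+(T-Q*T)*g_0*Q'+(T*g_1-Q*T*g_1)*Q'. \]
The same three bounds apply, with Lemma \ref{pos} used for $T*g_1\le T*g$. So ${\rm Right}(s',k)$ holds, and hence so does ${\rm Right}(s',k+s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By the law of large numbers, all but $o(1)$ of the mass of $P^{*k}$ lies on a set of $2^{(h+o(1))nk}$ permutations. For $k\le(1-\epsilon)L/h$ this is $o(n!)$, which gives the first limit.

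For the second, observe that either ${\rm Right}(0,k)$ or ${\rm Left}(0,k)$ implies $\|P^{*k}-U\|_{TV}\to0$. Indeed, $Q_0^\alpha$ is the point mass at the identity, so $f$ itself is tame. Its transform at the trivial representation is $1-o(1)$. Its transform at the sign representation is $o(1)$, since exchanging the middle letters of a switch shows that $|\hat P({\rm sign})|\le1-2p^2(1-p)$. By (\ref{planch}) and (A), $\|F-U\|_1\to0$. Also $\|P^{*k}-F\|_1\to0$.

Choose $p_0\ge\frac12$ so that $h\le1/9$ and $1/(4h)\ge2+2C_2$ for $p>p_0$. Put
\[ s_j=\lfloor L/2^j\rfloor,\qquad k_j=\lceil(L-s_j/2)/h\rceil. \]
Part 1 of Proposition \ref{zig} gives ${\rm Right}(s_1,k_1)$. Suppose that one of the two statements holds at $(s_j,k_j)$. Since $k_j=(L-s_{j+1})/h+O(1)$, part 2 gives the other at $(s_{j+1},k_j+2s_j+O(1))$. This time is at most $k_{j+1}=k_j+s_j/(4h)+O(1)$. So for every fixed $j$, one of the statements holds at $(s_j,k_j)$. A last application of part 2, with $s'=0$, shows that $L/h+2s_j+O(1)$ shuffles suffice. Take $j$ so large that $2^{1-j}<\epsilon$.
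\end{proof}

{\bf Remarks}

\begin{enumerate}
\item Some restriction on $p$ in Theorem \ref{main} is necessary. At $p=\frac12$ the cutoff is at $\frac32L$ rather than $L$. For small $p$, the number of initially adjacent pairs that are never separated is binomial with parameters $n-1$ and $(1-p)^k$. This forces about $L/\log(1/(1-p))$ shuffles, which exceeds $L/h$.
\item Part 1 of Proposition \ref{zig} with $s=0$ shows that for every $p$, $(1/h+C/p)L$ shuffles suffice, where $C$ is absolute. So the larger of the two lower bounds just mentioned is always correct up to an absolute factor.
\item We have not computed $p_0$, and the value that the proof gives is very close to 1. The true range of $p$ in which the entropy bound is sharp is not determined here, nor is the width of the cutoff window.
\end{enumerate}

\end{document}
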